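\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\GC}{\mathcal{C}_1}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The giant component in the hypercube]{The giant component in the hypercube:\\ distances, diameter and cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Retain each edge of the $d$-dimensional hypercube with probability $\lambda/d$, where $\lambda>1$ is fixed. The diameter of the giant component and its worst-case mixing time were recently shown to be of order $d$ and $d^2$. We obtain sharp asymptotics for the metric and for the random walk from a typical vertex. Two vertices of the giant at Hamming distance $yd$ are at graph distance $(\kappa(y)+o(1))d$ for an explicit function $\kappa$, and the diameter divided by $d$ converges to an explicit constant. The lazy walk from a typical vertex exhibits cutoff at time $\frac1{2\nu}d\log d$, where $\nu$ is the speed of simple random walk on a Poisson--Galton--Watson tree. We find the window and the limit profile, by way of a quenched local limit theorem.
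\end{abstract}

\maketitle

\section{Introduction}

Ding, Lubetzky and Peres~\cite{DLP} described the giant component of $\mathcal G(n,\lambda/n)$, $\lambda>1$, as a random kernel with subdivided edges, decorated by Poisson--Galton--Watson trees. Near the critical point, models of this kind were developed in order to find the diameter~\cite{DKLP} and the mixing time~\cite{DLPmix}. For fixed $\lambda$ both questions have precise answers. Let $\mu<1$ solve $\mu\e^{-\mu}=\lambda\e^{-\lambda}$. With high probability (w.h.p.) the diameter is
\begin{equation}\label{eq-ER}
\Big(\frac1{\log\lambda}+\frac2{\log(1/\mu)}+o(1)\Big)\log n\,,
\end{equation}
see~\cite{FR,RW}. The worst-case mixing time has order $\log^2n$~\cite{BKW,FoR}, while from a typical vertex the walk exhibits cutoff at a time of order $\log n$~\cite{BLPS}.

These results rest on the exchangeability of the vertices. The basic example of a host graph which has the same phase transition but also has a geometry is the hypercube $Q=\{0,1\}^d$. Retain each of its edges independently with probability $p=\lambda/d$. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} showed that a giant component $\GC$ appears when $\lambda>1$ (see also~\cite{BKL92}, and~\cite{Ana,DKKM,Kri} for recent developments). Bollob\'as, Kohayakawa and {\L}uczak~\cite{BKL94} asked in 1994 about its diameter, and Benjamini and Mossel~\cite{BM} asked about its mixing time. The first polynomial bounds are due to Erde, Kang and Krivelevich~\cite{EKK}, and they were improved in~\cite{DEKK}. Anastos, Diskin, Lichev and Zhukovskii~\cite{ADLZ} then showed that the diameter is $\Theta(d)$ and the worst-case mixing time is $\Theta(d^2)$. To our knowledge, neither the leading constant of the diameter nor the order of the mixing time from a typical vertex was known.

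Here we answer both questions in the sharp form that is known for $\mathcal G(n,\lambda/n)$. Write $|u-v|$ for Hamming distance, $\dist$ for distance in the percolated graph, and $H(y)=-y\log y-(1-y)\log(1-y)$. For $0\le y\le1$ and $x\ge y$ let
\begin{align}
\Psi(x,y)&=\inf_{\tau>0}\Big\{x\log\frac{\lambda x}{\e\tau}+y\log\sinh\tau+(1-y)\log\cosh\tau\Big\}\,,\label{eq-Psi}\\
\kappa(y)&=\inf\{x\ge y:\Psi(x,y)>0\}\,.\nonumber
\end{align}

\begin{maintheorem}\label{main-dist}
Fix $\lambda>1$, and let $\GC$ be the largest component of bond percolation on $\{0,1\}^d$ with $p=\lambda/d$. The following limits hold in probability as $d\to\infty$.
\begin{enumerate}[(a)]
\item Let $u\ne v$ be given vertices with $|u-v|/d\to y$. Conditionally on $u,v\in\GC$, we have $\dist(u,v)/d\to\kappa(y)$.
\item $\displaystyle\frac{\diam(\GC)}d\to\max_{0\le y\le1}\Big\{\kappa(y)+\frac{\log2+H(y)}{\log(1/\mu)}\Big\}$.
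\end{enumerate}
\end{maintheorem}

Several features of the metric can be read off from this (see Lemma~\ref{lem-kappa}). Since $\kappa(0)>0$, two vertices of the giant that are neighbors in the cube are typically at distance of order $d$. The distance agrees with the Hamming distance to leading order exactly when $\lambda y\ge\e$. When $\lambda\ge2\e$ the maximum is attained at $y=1/(1+\mu)$, and
\[
\diam(\GC)=\Big(\frac{\log(2+2/\mu)}{\log(1/\mu)}+o(1)\Big)d\qquad\text{w.h.p.}
\]
Taking $\tau=x$ in~\eqref{eq-Psi} gives $\kappa(\frac12)>\log2/\log\lambda$. Thus for every $\lambda>1$ the diameter exceeds the value~\eqref{eq-ER} for $n=2^d$ by a constant factor.

We turn to the random walk. Let $P$ be the kernel of the lazy simple random walk on the percolated graph, which holds with probability $\frac12$, and let $\pi$ be its stationary distribution on $\GC$. Let $q=\mu/\lambda$ be the extinction probability of a Poisson$(\lambda)$--Galton--Watson tree. Given survival, simple random walk on this tree has speed~\cite{LPP95}
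\[
\nu=\sum_{k\ge0}\frac{\e^{-\lambda}\lambda^k}{k!}\cdot\frac{k-1}{k+1}\cdot\frac{1-q^{k+1}}{1-q^2}>0\,.
\]

\begin{maintheorem}\label{main-cutoff}
Fix $\lambda>1$ and $\theta\in\mathbb R$, and let
\[
t=\Big\lfloor\frac{d\log d}{2\nu}+\frac{\theta d}\nu\Big\rfloor\,,\qquad b=\frac{\e^{-\theta}}{\sqrt d}\,,\qquad g(z)=2^{-d}(1+b)^{d-|z|}(1-b)^{|z|}\,.
\]
For a given vertex $u$, conditionally on $u\in\GC$, the following limits hold in probability:
\begin{gather}
\sum_{z\in\GC}\big|P^t(u,z)-2^dg(z-u)\pi(z)\big|\to0\,,\label{eq-llt}\\
\big\|P^t(u,\cdot)-\pi\big\|_{\mathrm{TV}}\to2\Phi\big(\tfrac12\e^{-\theta}\big)-1\,.\label{eq-profile}
\end{gather}
Here $\Phi$ is the standard normal distribution function.
\end{maintheorem}

So from a typical vertex the walk has cutoff at time $\frac1{2\nu}d\log d$, with a window of order $d$. This is much earlier than the worst-case mixing time. The profile is that of the full cube~\cite{DGM}. In $\mathcal G(n,\lambda/n)$ the cutoff time involves both the speed and the dimension of harmonic measure~\cite{BLPS}, whereas here only the speed appears. We do not address the constant in the worst-case mixing time, or the regime $\lambda\to1$.

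\subsection{Main techniques and comparison with earlier work}
In~\cite{DLP} the local trees are joined together by a uniform matching. That description is not available in the cube, and each theorem requires a substitute for it.

For Theorem~\ref{main-dist} we show in \S\ref{sec-connect} that any two exponentially large sets are joined by a path of the length predicted by the first moment, except with doubly exponentially small probability. The candidate paths are drawn from a bridge with independent coordinates. Such bridges, and the role of their subintervals, come from first-passage percolation on the cube, notably from the work of Martinsson~\cite{Mar16,Mar18}. For monotone paths the threshold $\e$ appears in~\cite{FP,ADEK}. Our second moment estimate reduces to the convexity of one explicit function. In \S\ref{sec-diam} we combine it with an analysis of slowly growing neighborhoods, in the spirit of~\cite{FR,RW}. There Harper's inequality lets us compare searches of linear size with a branching process, at only polynomial cost.

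For Theorem~\ref{main-cutoff} we use regeneration times on the tree, as in~\cite{BLPS}. However, by time $t$ the possible trajectories have covered the giant many times over, so the quenched law cannot be found by exploring a tree. We show instead in \S\ref{sec-walk} that $P^t(u,z)$ is essentially determined by the environment near $u$ and near $z$. The point is that a second walk from $u$ to $z$ is very unlikely to approach the first one away from its ends. We prove this by applying the symmetry of the cube to its longest excursion, and the Varopoulos--Carne bound to the rest of its trajectory.

\section{Preliminaries}

We view $Q$ as the group $\mathbb Z_2^d$ and denote the percolation configuration by $\omega$. We put $L=\log(1/\mu)$, and write PGW for the Poisson$(\lambda)$--Galton--Watson tree. Implicit constants may depend on $\lambda$ and on the other fixed parameters, and $d$ is always large.

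\subsection{Walks and small sets in the cube}
Let $N_\ell(k)$ be the number of walks of length $\ell$ between two vertices at Hamming distance $k$. Treating the coordinates separately gives
\begin{equation}\label{eq-gf}
\sum_\ell N_\ell(k)\frac{\tau^\ell}{\ell!}=\sinh^k\tau\,\cosh^{d-k}\tau\,.
\end{equation}
Hence, for $\ell\ge\max\{k,1\}$,
\begin{equation}\label{eq-long}
N_\ell(k)p^\ell\le3\sqrt\ell\,\exp\big(d\,\Psi(\ell/d,k/d)\big)\,.
\end{equation}
Since $\cosh^2=1+\sinh^2$, we have $N_\ell(k+2)\le N_\ell(k)$. With $j=\lceil\ell/2\rceil$ it follows that
$d^{-\ell}N_\ell(k)\le d^{-2j}N_{2j}(0)\le(2j-1)!!\,d^{-j}\le(j/d)^j$.
So for fixed $C\ge1$ and $j_0\ge1$, uniformly in $k$,
\begin{equation}\label{eq-short}
\sum_{2j_0-1\le\ell\le d/(4C^2)}(C/d)^\ell N_\ell(k)=O(d^{-j_0})\,.
\end{equation}

Harper's inequality~\cite{Har} states that a set $U\subset Q$ spans at most $\frac12|U|\log_2|U|$ edges. Repeatedly removing a vertex of minimum degree, we can therefore orient $Q[U]$ with out-degrees at most $\log_2|U|$. Writing the adjacency matrix $A_U$ as the sum of the matrix of this orientation and its transpose, we get
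\begin{equation}\label{eq-norm}
\|A_U\|\le2\sqrt{d\log_2|U|}\,.
\end{equation}

\subsection{The function $\kappa$}
The function $\Psi$ is continuous, and $\Psi(y,y)=y\log(\lambda y/\e)$. For $x>y$ the infimum in~\eqref{eq-Psi} is attained at the unique $\tau$ with
\begin{equation}\label{eq-alpha}
x=\tau\alpha\,,\qquad\text{where }\alpha=y\coth\tau+(1-y)\tanh\tau\,.
\end{equation}

\begin{lemma}\label{lem-kappa}
The function $\kappa$ is positive, continuous and non-decreasing, and $\kappa(y)=y$ if and only if $\lambda y\ge\e$. We have $\Psi(x,y)>0$ for $x>\kappa(y)$, and $\Psi(x,y)<0$ whenever $x>0$ and $y\le x<\kappa(y)$.
\end{lemma}
\begin{proof}
For $x>y$ we have $\partial_x\Psi=\log(\lambda\alpha)$ and
\[
\Psi=x\log(\lambda\alpha)-x+\log\cosh\tau+y\log\tanh\tau<x\log(\lambda\alpha)\,,
\]
because $x\ge\tau\tanh\tau>\log\cosh\tau$. Thus $\Psi(\cdot,y)$ is strictly increasing wherever it is nonnegative. It tends to infinity with $x$. As $x\downarrow y$, we have $\alpha\to\infty$ if $y>0$, and $\alpha\to0$ if $y=0$. This gives the sign of $\Psi$, the positivity of $\kappa$, and the criterion for $\kappa(y)=y$. Continuity of $\kappa$ follows from the sign pattern and the continuity of $\Psi$. Finally, $\Psi$ is non-increasing in $y$.
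\end{proof}

Together with \eqref{eq-long} and~\eqref{eq-short}, this yields the first moment bound.

\begin{corollary}\label{cor-first}
Let $\epsilon>0$, $k\ge1$ and $k/d\to y$. Then $\sum_{\ell\le(\kappa(y)-\epsilon)d}N_\ell(k)p^\ell$ tends to $0$. If $y>0$, it is $\e^{-\Omega(d)}$.
\end{corollary}

\subsection{Embedding trees at random}
A labeling of the edges of a rooted tree by $\{1,\dots,d\}$ is \emph{proper} if adjacent edges get different labels. It defines a map $\phi$ from the tree to $Q$, which sends the root to $0$ and flips coordinate $i$ across each edge labeled $i$. Under a uniform proper labeling, the image of any path is a non-backtracking random walk.

\begin{lemma}\label{lem-embed}
Let $T$ have at most $d\log^3d$ vertices and maximum degree at most $\log d$. Under a uniform proper labeling, w.h.p.\ (uniformly in $T$) the map $\phi$ is injective, and all $a,a'\in T$ satisfy
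\begin{equation}\label{eq-embed}
\big|d-2|\phi(a)-\phi(a')|-d\,\e^{-2\dist_T(a,a')/d}\big|\le d^{0.6}\,.
\end{equation}
\end{lemma}
\begin{proof}
The labels along a path of length $m$ can be generated from an i.i.d.\ sequence by deleting immediate repetitions. Except with probability $d^{-\omega(1)}$, at most $d^{0.1}$ terms are deleted. After $m$ i.i.d.\ flips, $d-2|\cdot|$ has mean $d(1-2/d)^m=d\e^{-2m/d}+O(1)$. The bounded differences inequality and a union bound now give~\eqref{eq-embed}.

This rules out $\phi(a)=\phi(a')$ when $m=\dist_T(a,a')\ge d^{0.7}$. Equality is impossible when $m=2$ or $m$ is odd. In the remaining cases its probability is at most $2d^{-m}N_m(0)$, which is $O(d^{-2})$ for $m=4$ and $O(d^{-3})$ for $m\ge6$. There are at most $|T|\log^4d$ pairs of the first kind and $|T|^2$ of the second.
\end{proof}

\subsection{Quoted results}\label{sec-quoted}
By~\cite{AKS,BKL92}, w.h.p.\ $|\GC|=(1-q+o(1))2^d$.

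\emph{Janson's inequality}~\cite[Theorem 2.14]{JLR}. Let $X$ count the open members of a family of edge sets. Let $\Delta$ be the sum, over ordered pairs of intersecting (possibly equal) members, of the probability that both are open. Then $\P(X=0)\le\exp(-(\E X)^2/2\Delta)$.

\emph{The Varopoulos--Carne bound}~\cite[Theorem 13.4]{LP}, together with $\dist(z,z')\ge|z-z'|$, shows that for every $\omega$,
\begin{equation}\label{eq-VC}
P^s(z,z')\le2\sqrt d\,\exp\big(-|z-z'|^2/2s\big)\,.
\end{equation}

\emph{The backbone}~\cite[\S5.7]{LP}. Given survival, the vertices of a PGW that have infinitely many descendants form a Galton--Watson tree, in which a vertex has exactly one child with probability $\mu$. The rest of the tree is obtained by attaching an independent Poisson$(\mu)$--Galton--Watson tree at each backbone vertex.

\emph{Regeneration}~\cite{LPP96,Piau}; see also~\cite{BLPS}. Run the lazy walk on a PGW conditioned to survive, and average over the tree. A \emph{regeneration time} is a time at which the walk has just crossed an edge that it crosses at no other time. A \emph{slab} records the trajectory between two consecutive regeneration times, along with the children of the vertices visited. There are infinitely many slabs. They are i.i.d.\ and independent of the record up to the first regeneration time. That time, and the duration of a slab, have finite moments of all orders. The mean depth gained in a slab is $\nu/2$ times its mean duration. (The cited results concern the non-lazy walk; the lazy version follows by inserting geometric holding times.)

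\section{Connecting two large sets}\label{sec-connect}

The following theorem is the main step towards the upper bounds in Theorem~\ref{main-dist}. The set $S$ will consist of vertices whose edges have already been revealed.

\begin{theorem}\label{thm-connect}
For all $\epsilon,\beta\in(0,1)$ there is $\eta_0>0$ such that the following holds for each fixed $\eta\in(0,\eta_0]$, with $n_1=\lfloor\e^{\eta d}\rfloor$. Let $S,A,B\subset Q$ be disjoint, with $|S|\le2n_1$ and $|A|,|B|\ge\beta n_1$. Then, except with probability $\exp(-\e^{\Omega(d)})$, some $u\in A$ and $v\in B$ are joined by an open path in $Q\setminus S$ of length at most $(\kappa(|u-v|/d)+\epsilon)d$.
\end{theorem}

We may assume that $|A|=|B|=\lceil\beta n_1\rceil$. For $y\in[0,1]$ put $x=\kappa(y)+\epsilon/2$, and define $\tau,\alpha$ by~\eqref{eq-alpha}. Since $\Psi(x,y)>0$, there is $\lambda'\in(0,\lambda)$ such that
\begin{equation}\label{eq-critical}
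x\log(\lambda'\alpha/\e)+y\log\sinh\tau+(1-y)\log\cosh\tau=0\,.
\end{equation}
Let $p'=\lambda'/d$. The quantities $x,\tau,\alpha,\lambda'$ are continuous and positive in $y$, hence bounded away from $0$ and $\infty$. For $0\le s\le\tau$ define
\begin{align*}
y_s&=\sinh s\,\Big(y\,\frac{\cosh(\tau-s)}{\sinh\tau}+(1-y)\frac{\sinh(\tau-s)}{\cosh\tau}\Big)\,,\\
F(s)&=\alpha s\log(\lambda'\alpha/\e)+y_s\log\sinh s+(1-y_s)\log\cosh s\,.
\end{align*}

\begin{lemma}\label{lem-convex}
We have $F(0+)=F(\tau)=0$, and $F<0$ on $(0,\tau)$.
\end{lemma}
\begin{proof}
The boundary values follow from $y_s=O(s)$, $y_\tau=y$ and~\eqref{eq-critical}. Differentiation gives $y_s'=y_s\coth s-(1-y_s)\tanh s$ and $y_s''=4y_s-2$. Hence, with $h=\tanh^2s\in(0,1)$,
\[
F''(s)=y_s\big(\log h+h^{-1}-1\big)+(1-y_s)\big(h-1-\log h\big)\,.
\]
Both brackets are positive and $y_s\in[0,1]$, so $F$ is strictly convex.
\end{proof}

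Given $\eta$, fix $\rho\in(0,1/(4\lambda^2))$ with $H(\rho)\le\eta/2$. Consider a self-avoiding path whose ends are at Hamming distance $yd$, where $y\ge\rho$. Call it \emph{typical} if
\begin{itemize}
\item its length is $xd+O(d^{2/3})$, and
\item the ends of each subpath with $m$ edges are at Hamming distance $y_sd+O(d^{2/3})$, where $s=\min\{m/(\alpha d),\tau\}$.
\end{itemize}
The implicit constants are fixed by the next proof. Since $y_s\ge\rho s/\sinh\tau$,
\begin{equation}\label{eq-sep}
\text{vertices at Hamming distance $\le4$ are $O(d^{2/3})$ steps apart}
\end{equation}
on any typical path. Let $\cP_{uv}$ be the set of typical paths from $u$ to $v$ that avoid $S$.

\begin{lemma}\label{lem-many}
If $\eta_0$ is small enough, then at least a quarter of the pairs $(u,v)\in A\times B$ satisfy $|u-v|\ge\rho d$ and $\sum_{\gamma\in\cP_{uv}}(p')^{|\gamma|}\ge\e^{-o(d)}$.
\end{lemma}
\begin{proof}
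Choose $(u,v)$ uniformly from $A\times B$, and let $|u-v|=k=yd$. Since $|B|\gg\e^{H(\rho)d}$, w.h.p.\ $y\ge\rho$. Flip each coordinate at the points of an independent rate-one Poisson process on $[0,\tau]$, conditioned on the parity needed to move from $u$ to $v$. This gives a random walk $\Gamma$ from $u$ to $v$, whose time reversal is the corresponding walk from $v$ to $u$.

A coordinate flips at time $s$ at rate $\coth(\tau-s)$ or $\tanh(\tau-s)$, according to the parity of its remaining flips. So there is $C_1=C_1(\epsilon,\lambda)$ with the following property.
\begin{itemize}
\item[$(*)$] Given the past, the probability that the next step occurs before time $3\tau/4$ and uses a prescribed coordinate is at most $C_1/d$.
\end{itemize}

\emph{Regularity.} In any time interval of length $s$, the expected number of flips is $\alpha sd$. The expected number of coordinates flipped an odd number of times is $y_sd$. Both are sums of independent variables with bounded exponential moments. By Chernoff bounds on a grid of mesh $1/d$, w.h.p.\ both are within $d^{2/3}$ of their means in all intervals.

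\emph{Loops.} On this event~\eqref{eq-sep} holds for $\Gamma$. So every closed subwalk has $O(d^{2/3})$ steps, and takes place within $[0,3\tau/4]$ or within $[\tau/4,\tau]$. By $(*)$, time reversal and~\eqref{eq-short}, the expected total length of such subwalks is at most
\[
O(d)\sum_{2\le m\le d^{0.7}}m\,(C_1/d)^mN_m(0)=O(1)\,.
\]
Thus w.h.p.\ loop-erasure removes at most $\log d$ steps, and leaves a typical path.

\emph{Avoiding $S$.} Let $\delta>0$ be small, and let $U$ be the set of vertices within distance $\delta d$ of $A$. Then $\log|U|\le(\eta+H(\delta))d$. By $(*)$ and~\eqref{eq-norm}, the probability that $\Gamma$ hits $S$ within its first $\delta d$ steps and before time $3\tau/4$ is at most
\[
\sum_{j\ge1}\frac{(C_1/d)^j}{|A|}\langle\one_A,A_U^j\one_{S\cap U}\rangle\le\sqrt{2/\beta}\,\sum_{j\ge1}\Big(3C_1\sqrt{\eta+H(\delta)}\Big)^j.
\]
Fix $\delta$ so that this is at most $\frac1{10}$ whenever $\eta\le H(\delta)$. The same bound holds for the reversed walk.

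Choose $s_*=s_*(\delta)\in(0,\min_y\tau/4)$ so that w.h.p.\ each of the intervals $[0,s_*]$ and $[\tau-s_*,\tau]$ contains at most $\delta d$ steps. At any time in $[s_*,\tau-s_*]$ the coordinates are independent, and each takes either value with probability at least some $c=c(\delta)>0$. The jump rate in this interval is $O(d)$. Hence the probability of visiting $S$ during it is $O(d)|S|(1-c)^d$, which is $o(1)$ if $\eta_0$ is small.

Altogether, with probability at least $0.7$ the loop-erasure of $\Gamma$ lies in $\cP_{uv}$ and is at most $\log d$ steps shorter than $\Gamma$. For at least a quarter of the pairs, this has conditional probability at least $\frac12$. A given walk of length $\ell=xd+O(d^{2/3})$ has probability
\[
\frac{\tau^\ell}{\ell!\,\sinh^k\tau\,\cosh^{d-k}\tau}=(p')^\ell\,\e^{o(d)}\,,
\]
by Stirling's formula and~\eqref{eq-critical}. Each path is obtained from at most $d^{O(\log d)}$ walks by erasing at most $\log d$ steps, and the lemma follows.
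\end{proof}

\begin{lemma}\label{lem-overlap}
Let $|u-v|\ge\rho d$, and let $\gamma$ be a typical path, with arbitrary ends. The sum of $(p')^{|\gamma'\setminus\gamma|}$ over the paths $\gamma'\in\cP_{uv}$ that meet $\gamma$ is at most $\e^{o(d)}$. If $\gamma$ stays at Hamming distance more than $\rho d$ from both $u$ and $v$, this sum is $\e^{-\Omega(d)}$.
\end{lemma}
\begin{proof}
Here $|\gamma'\setminus\gamma|$ counts edges. Cut $\gamma'$ at each of its visits to $\gamma$. Every piece is either an edge of $\gamma$, or an \emph{excursion}, which uses no edge of $\gamma$ and ends in $V(\gamma)\cup\{v\}$. Give an excursion with $m$ edges the weight $(p')^m$, and call it \emph{long} if $m\ge\rho d$.

Consider the short excursions from a given vertex. By~\eqref{eq-sep}, those with $m\le2$ have $O(d^{2/3})$ possible endpoints, and the others have $O(d)$. By~\eqref{eq-short} their total weight is
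\[
O(d^{2/3})\,O(d^{-1})+O(d)\,O(d^{-2})=O(d^{-1/3})\,.
\]
Next consider long excursions with given length $m$ and given ends. As $\gamma'$ is typical, the ends are at distance $y_sd+O(d^{2/3})$, where $s=\min\{m/(\alpha d),\tau\}$. Evaluating~\eqref{eq-gf} at $s$ shows that their total weight is at most $\exp(dF(s)+o(d))$.

There are $O(d)$ pieces, and $O(1)$ of them are long excursions. Fix the number of pieces, and fix the positions, lengths and ends of the long excursions. There are $d^{O(1)}$ ways to do so. Now sum over the other pieces in order. An edge of $\gamma$ is determined by the preceding piece, except for a choice of direction at the start of $\gamma'$ or after an excursion. These pieces therefore contribute at most $O(1)\,(1+O(d^{-1/3}))^{O(d)}=\e^{o(d)}$. The first assertion follows since $F\le0$.

In the situation of the second assertion, the first piece is an excursion with at least $\rho d$ edges, and at least $\rho d$ edges follow it. Its parameter $s$ is then bounded away from $0$ and from $\tau$. By Lemma~\ref{lem-convex} and compactness, $F(s)$ is bounded above by a negative constant.
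\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-connect}}]
Among the pairs given by Lemma~\ref{lem-many}, at least $|A||B|/(4d)$ have the same Hamming distance $yd$. Greedily select from these $M\ge|A|/(8d)$ pairs $(u_i,v_i)$ with no common vertices. Thin the percolation to density $p'$, and let $X$ count the open paths in $\bigcup_i\cP_{u_iv_i}$. Then $\E X\ge M\e^{-o(d)}$.

A typical path passes within distance $\rho d$ of at most $O(d)\e^{H(\rho)d}$ vertices. So Lemma~\ref{lem-overlap} gives
\[
\Delta\le\E X\cdot\big(\e^{\eta d/2+o(d)}+M\e^{-\Omega(d)}\big)\,.
\]
Since $M=\e^{\eta d-o(d)}$, we obtain $(\E X)^2/\Delta\ge\e^{\Omega(d)}$, and Janson's inequality applies. Every path counted by $X$ avoids $S$ and has length at most $(\kappa(y)+\epsilon)d$.
\end{proof}

\section{Distances in the giant component}\label{sec-diam}

We explore the component of a vertex $u$ by breadth-first search. To \emph{process} a vertex, we reveal its edges to all undiscovered vertices, and put its new children in the queue in uniformly random order. Vertices that are discovered but not yet processed are \emph{active}.

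Let $n_0=\lceil Kd\rceil$, where $K=K(\lambda)\ge2\log2/((1-\mu)L)$ is a large constant. Call $u$ \emph{large} if its component has at least $n_0$ vertices. For such $u$, let $\cT_u$ be the ordered tree of the vertices discovered by the time $n_0$ vertices have been processed. Let $w(u)$ be the last processed vertex, and let $r(u)=\dist(u,w(u))$. The active vertices of $\cT_u$ have depth $r(u)$ or $r(u)+1$.

Fix $C_0$ so that the probability of $|\cT_u|>C_0d$ is at most $4^{-d}$, both in the cube and for the same search on a PGW. Trees with at most $C_0d$ vertices are called \emph{admissible}. Thus w.h.p.\ every $\cT_u$ is admissible.

\subsection{After the first $n_0$ steps}
The next theorem reduces distances to the quantities $r(u)$.

\begin{theorem}\label{thm-upper}
Fix $\epsilon>0$. W.h.p., for every two large vertices $u,v$ there are processed vertices $w\in\cT_u$ and $w'\in\cT_v$ with
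\[
\dist(u,v)\le r(u)+r(v)+\big(\kappa(|w-w'|/d)+\epsilon\big)d\,.
\]
In particular, w.h.p.\ $\GC$ is exactly the set of large vertices.
\end{theorem}
\begin{proof}
Fix $\beta\in(0,1)$ with $1+3\beta\le\lambda$, and let $\eta$ be small. Suppose that the search from $u$ processes $n$ vertices, where $n_0\le n\le n_1=\lfloor\e^{\eta d}\rfloor$, and that at most $\beta n$ are then active. By Harper's inequality it has made at least $nd-2n\log_2(2n)\ge(1-3\eta)nd$ queries. Fewer than $(1+\beta)n$ of these found an open edge. If $\lambda(1-3\eta)\ge1+2\beta$, this has probability at most $\e^{-cn}$, where $c=c(\lambda)>0$. So for $K$ large, w.h.p.\ it happens for no $u$ and no $n$.

On that event the search from every large $u$ goes on to process $n_1$ vertices, and more than $\beta n_1$ are then active. Moreover, the depth increases by at most one while the number of processed vertices grows by a factor $1+\beta$. Hence there is $C_2=C_2(\lambda)$ such that all vertices discovered by then have depth at most $r(u)+C_2\eta d$. Each vertex active at that time is within distance $C_2\eta d+1$ of a processed vertex of $\cT_u$.

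Run the searches from $u$ and from $v$ for $n_1$ steps each. If they discover a common vertex, then $\dist(u,v)\le r(u)+r(v)+2C_2\eta d$. Otherwise, let $A$ and $B$ be the two active sets, and let $S$ be the set of all processed vertices. No edge of $Q\setminus S$ has been revealed. We apply Theorem~\ref{thm-connect} with $\epsilon/2$, and take a union bound over $u,v$. Since $\kappa$ is uniformly continuous, the result follows for small $\eta$.
\end{proof}

\subsection{The first $n_0$ steps}
We compare this part of the search with a branching process.

\begin{lemma}\label{lem-compare}
For an admissible ordered tree $\mathfrak t$, let $\mathrm{GW}(\mathfrak t)$ be the probability that the search on a PGW produces $\mathfrak t$.
\begin{enumerate}[(a)]
\item The probability that $\cT_u$ has shape $\mathfrak t$ is at most $d^{O(1)}\mathrm{GW}(\mathfrak t)$. It is at least $d^{-O(1)}\mathrm{GW}(\mathfrak t)$ if all degrees in $\mathfrak t$ are at most $\log d$.
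\item If $T,T'\subset Q$ are disjoint admissible ordered trees, then
\[
\P(\cT_u=T,\ \cT_v=T')\le d^{O(1)}\,\P(\cT_u=T)\,\P(\cT_v=T')\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k_1,\dots,k_{n_0}$ be the numbers of children of the processed vertices, so that $\mathrm{GW}(\mathfrak t)=\e^{-\lambda n_0}\lambda^{|\mathfrak t|-1}/\prod k_i!$. Let $T$ be an injective embedding of $\mathfrak t$ rooted at $u$. By Harper's inequality, a search that produces $T$ makes $n_0d-O(d\log d)$ queries. Therefore
\[
\P(\cT_u=T)=d^{\pm O(1)}\,p^{|\mathfrak t|-1}\e^{-\lambda n_0}\Big/\prod k_i!\,.
\]
There are at most $d^{|\mathfrak t|-1}$ embeddings. If the degrees are at most $\log d$, then a fraction $d^{-O(1)}$ of all labelings are proper, and most of those are injective by Lemma~\ref{lem-embed}. This proves (a).

In (b), an edge queried by both searches joins $T$ to $T'$ and is closed. By Harper's inequality there are $O(d\log d)$ such edges, and $(1-p)^{-O(d\log d)}=d^{O(1)}$.
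\end{proof}

Let $\mathcal E_u(\ell)$ be the event that $u$ is large, $\cT_u$ is admissible, $r(u)\ge\ell$, and all active vertices of $\cT_u$ lie within Hamming distance $\log^3d$ of $w(u)$.

\begin{lemma}\label{lem-thin}
\begin{enumerate}[(a)]
\item The probability that $u$ is large, $\cT_u$ is admissible and $r(u)=r$ is at most $\mu^r\e^{O(\sqrt d)}$.
\item If $\ell\le d\log2/L$, then $\P(\mathcal E_u(\ell))\ge\mu^\ell d^{-O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem-compare}(a) we may work on a PGW. Let $Z_j$ be its generation sizes.

(a) We may assume that $r>\sqrt d$. The generations before the $r$th are nonempty, and contain at most $n_0$ vertices in total. So $1\le Z_j\le2K\sqrt d$ for some $j\in[r-\sqrt d,r)$. The offspring generating function has derivative $\mu$ at its fixed point $q$, whence $\E[Z_jq^{Z_j}]=q\mu^j$. Markov's inequality gives the claim.

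(b) With probability $(1-q)\mu^\ell$, the tree survives and its backbone has a single vertex $a$ in generation $\ell$. Condition on this. The $\ell$ backbone vertices before $a$, together with the finite trees attached to them, have expected total size $\ell/(1-\mu)\le n_0/2$. So with probability at least $\frac12$ the search reaches depth $\ell$.

Also, w.h.p.\ these finite trees have height at most $\log^2d$, the vertex $a$ has at least $n_0$ descendants within $\log^2d$ generations, and all degrees seen by the search are at most $\log d$. In that case the last processed vertex and all active vertices lie within distance $O(\log^2d)$ of $a$. Finally, inadmissible outcomes have unconditional probability at most $4^{-d}=o(\mu^\ell)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main-dist}}]
\emph{Part (a).} By Harris' inequality, the probability that $u$ and $v$ are both large is bounded away from $0$. The lower bound on the distance is Corollary~\ref{cor-first}. By Lemma~\ref{lem-thin}(a), w.h.p.\ $r(u),r(v)\le d^{2/3}$ if these vertices are large. The vertices $w,w'$ of Theorem~\ref{thm-upper} then satisfy $|w-w'|=yd+o(d)$, which gives the upper bound.

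\emph{Part (b), upper bound.} By Lemma~\ref{lem-thin}(a), w.h.p.\ $r(u)\le(\log2+\epsilon)d/L$ for all large $u$. If $\cT_u$ and $\cT_v$ intersect, then $\dist(u,v)\le r(u)+r(v)+2$, which is within the claimed bound (take $y=\frac12$).

For the other pairs, fix $r,r',k$. Count the quadruples $(u,v,w,w')$ such that $\cT_u,\cT_v$ are disjoint and admissible, $r(u)=r$, $r(v)=r'$, and $w\in\cT_u$, $w'\in\cT_v$ are at Hamming distance $k$. Two marked trees can be translated in $2^d\binom dk$ ways so that their marks are at distance $k$. By Lemmas~\ref{lem-compare}(b) and~\ref{lem-thin}(a), the expected count is at most
\[
2^d\binom dk\mu^{r+r'}\e^{O(\sqrt d)}\,.
\]
So w.h.p.\ all such quadruples have $r+r'\le(\log2+H(k/d)+\epsilon)d/L$. Theorem~\ref{thm-upper} now gives the upper bound.

\emph{Part (b), lower bound.} By continuity it suffices to treat a fixed $y\in(0,1)$. Let $k=\lfloor yd\rfloor$ and $0<\epsilon<H(y)/2$, and put
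\[
\ell_1=\lfloor(H(y)-2\epsilon)d/L\rfloor\,,\qquad\ell_2=\lfloor(\log2-2\epsilon)d/L\rfloor\,.
\]
Put $P_i=\P(\mathcal E_u(\ell_i))$, $M=\lfloor\e^{-\epsilon d}2^d\rfloor$ and $\varpi=2^{-d}\binom dk$. By Lemma~\ref{lem-thin}(b), both $MP_1\varpi$ and $MP_2$ tend to infinity.

Run searches of at most $n_0$ steps, one after another, from independent uniform vertices $u_1,\dots,u_{2M}$. Search $i\le M$ \emph{succeeds} if $\mathcal E_{u_i}(\ell_1)$ holds, and search $j>M$ succeeds if $\mathcal E_{u_j}(\ell_2)$ holds. Let $Y$ count the pairs $i\le M<j$ of successful searches with disjoint trees and $|w(u_i)-w(u_j)|=k$. We claim that w.h.p.
\begin{equation}\label{eq-Y}
Y\ge\tfrac14M^2P_1P_2\varpi\,.
\end{equation}

To see this, take independent configurations $\omega_1,\dots,\omega_{2M}$, and generate $\omega$ by letting search $i$ copy from $\omega_i$ each edge not revealed earlier. Call the search from $u_i$ in $\omega_i$ the \emph{ideal} search. It is \emph{spoiled} if its tree comes within Hamming distance $1$ of a vertex processed by an earlier actual search. An unspoiled ideal search coincides with the actual one, and its tree is disjoint from all earlier trees.

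Given the past, and given that the ideal search succeeds, its tree is positioned by a uniform translation. So it is spoiled with conditional probability at most $C_0d\cdot2Mn_0(d+1)2^{-d}=o(1)$.

Now condition on the success of the ideal search $j>M$. Its last processed vertex is uniform and independent of the first $M$ searches. The number of ideal successes $i\le M$ whose last processed vertex is at distance $k$ from it is $\Bin(M,P_1\varpi)$. The expected number of spoiled ones among them is $o(MP_1\varpi)$. Thus, with conditional probability $1-o(1)$, search $j$ is unspoiled and has at least $MP_1\varpi/2$ unspoiled partners. The number of ideal successes $j>M$ is $\Bin(M,P_2)$, so~\eqref{eq-Y} follows by Markov's inequality.

Call a pair counted by $Y$ \emph{bad} if active vertices of its two trees are joined by an open path of length at most $(\kappa(y)-\epsilon)d$ that avoids the processed vertices of both. Given these two searches only, the edges of any such path are unrevealed. Its ends are at Hamming distance $k+O(\log^3d)$. By Lemma~\ref{lem-compare}(b) and Corollary~\ref{cor-first}, the expected number of bad pairs is $\e^{-\Omega(d)}M^2P_1P_2\varpi$. Hence w.h.p.\ some pair $(u,v)=(u_i,u_j)$ counted by $Y$ is not bad.

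Both vertices are large, so they lie in $\GC$. On a geodesic from $u$ to $v$, take the last vertex in $\cT_u$, and the first subsequent vertex in $\cT_v$. Both are active, because all open neighbors of a processed vertex have been discovered. Therefore
\[
\dist(u,v)\ge\ell_1+\ell_2+(\kappa(y)-\epsilon)d\,,
\]
and letting $\epsilon\to0$ completes the proof.
\end{proof}

\section{Random walk on the giant component}\label{sec-walk}

Let $t,b,g$ be as in Theorem~\ref{main-cutoff}, and start the lazy walk $(X_s)$ at $u=0$. Put $R=\lceil d^{0.9}\rceil$. Let $\omega[z]$ be the restriction of $\omega$ to the edges with both ends within Hamming distance $R+2$ of $z$, translated so that $z$ is at the origin. Let $\cF_z=\sigma(\omega[0],\omega[z])$. Define
\[
\chi(z)=\deg(z)\,\one\{\text{the component of $z$ has at least $d^{0.1}$ vertices}\}\,,
\]
which is a function of $\omega[z]$, and let $\bar\chi=\E\chi(0)$. Let $\P^*$ be the joint law of $\omega$ and the walk, weighted by $\chi(0)/\bar\chi$. Let $\mathbb B$ be the law of $\omega[0]$ under $\P^*$.

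Call a trajectory $(x_0,\dots,x_t)$ \emph{regular} if
\begin{equation}\label{eq-reg}
\big|d-2|x_j-x_i|\big|\le d\,\e^{-0.9\nu(j-i)/d}+d^{0.7}\qquad\text{whenever }j-i\ge d^{0.75}.
\end{equation}
Let $Z(z)$ be the probability, given $\omega$, that the trajectory is regular and $X_t=z$. Theorem~\ref{main-cutoff} will follow from one annealed and one quenched statement.

\begin{theorem}\label{thm-annealed}
Under $\P^*$ the trajectory is regular w.h.p., and the law of $(\omega[0],X_t,\omega[X_t])$ is within $o(1)$ of $\mathbb B\otimes g\otimes\mathbb B$ in total variation.
\end{theorem}

\begin{theorem}\label{thm-quenched}
We have $\sum_z\E\big|Z(z)-\E[Z(z)\mid\cF_z]\big|\le\exp(-d^{0.8}/2)$.
\end{theorem}

\subsection{The annealed law}
We begin with the non-backtracking walk.

\begin{lemma}\label{lem-NB}
Let $m=\frac14d\log d+\frac12\theta d+o(d)$. The law of the non-backtracking walk on $Q$ after $m$ steps from $0$ is within $o(1)$ of $2g(z)\one\{|z|\equiv m\bmod2\}$ in total variation.
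\end{lemma}
\begin{proof}
Let $\varphi_m$ be the Fourier coefficient of this law at a character of weight $j$, and let $\sigma=1-2j/d$. Then $\varphi_0=1$, $\varphi_1=\sigma$ and
\[
(d-1)\varphi_{m+1}=d\sigma\varphi_m-\varphi_{m-1}\,.
\]
If $|\sigma|\le\frac12$, induction gives $|\varphi_m|\le0.6^m$. If $\sigma>\frac12$, the ratios $h_m=\varphi_m/\varphi_{m-1}$ satisfy $h_{m+1}=\sigma-(h_m^{-1}-\sigma)/(d-1)$. By induction $\sigma-3/(d-1)\le h_m\le\sigma$, so
\[
0\le\varphi_m\le\sigma^m\le\big((1+o(1))b\big)^j\,.
\]
For fixed $j$ the recursion then gives $h_m=\sigma-O(d^{-2})$, so that $\varphi_m=(1+o(1))b^j$. Replacing $j$ by $d-j$ multiplies $\varphi_m$ by $(-1)^m$.

The target measure has coefficients $b^j+(-1)^mb^{d-j}$, and $\binom djb^{2j}\le\e^{-2\theta j}/j!$. By dominated convergence, the sum over all characters of the squared differences tends to $0$. Parseval's identity and Cauchy--Schwarz complete the proof.
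\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-annealed}}]
\emph{Step 1: passing to a tree.} Reveal the edges at each vertex when the walk first visits it. Compare this with the same exploration on a Galton--Watson tree with $\Bin(d-1,p)$ offspring ($\Bin(d,p)$ at the root), carrying a uniform proper labeling. The two can be coupled so that the first is the image of the second under $\phi$, as long as $\phi$ is injective on the visited vertices and their children.

The relative entropy of either binomial law with respect to Poisson$(\lambda)$ is $O(d^{-2})$, and $t=o(d^2)$. By the chain rule and Pinsker's inequality, we may therefore replace the tree by a PGW $T$, at a cost $o(1)$ in total variation. W.h.p.\ the explored tree has maximum degree at most $\log d$, so Lemma~\ref{lem-embed} applies to it. Thus w.h.p.\ the coupling succeeds up to time $t$, and~\eqref{eq-embed} holds.

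If $T$ is finite, then w.h.p.\ it has fewer than $d^{0.1}$ vertices and is fully explored. If it is infinite, then w.h.p.\ more than $d^{0.1}$ vertices are visited. Degrees have bounded second moments, so $\bar\chi\to\lambda(1-q^2)$. Comparing with $|\GC|=(1-q+o(1))2^d$, we also get
\begin{equation}\label{eq-chi}
\E\big|\chi(0)-\deg(0)\one\{0\in\GC\}\big|\to0\,.
\end{equation}
Under the coupling, $\P^*$ corresponds up to $o(1)$ to a PGW that is conditioned to survive and weighted by the degree of its root. The weighting affects only the record up to the first regeneration time.

\emph{Step 2: regularity.} Use the moment bounds of \S\ref{sec-quoted}, Rosenthal's inequality and a union bound. W.h.p.\ the first regeneration time and the durations of the first $t$ slabs are at most $d^{0.01}$. Also, w.h.p.\ over every block of $n\ge d^{0.7}$ consecutive slabs among these, the total duration and the total gain in depth are within $n^{0.6}$ of their means. Hence for $0\le i<j\le t$ with $j-i\ge d^{0.75}$, the positions at times $i$ and $j$ are at tree distance
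\begin{equation}\label{eq-treedist}
\tfrac\nu2(j-i)+O\big((j-i)^{0.6}\big)\,.
\end{equation}
Together with~\eqref{eq-embed}, this gives~\eqref{eq-reg}.

\emph{Step 3: the two ends.} Split the record into three pieces. The \emph{initial piece} runs up to regeneration number $3R$. The \emph{final piece} consists of the slab containing time $t$, with that time marked, and the $3R$ slabs before it. The \emph{middle piece} is the rest. Let $m$ be the depth gained in the middle piece. W.h.p.\ the two end pieces last $O(R)$ steps, and by~\eqref{eq-treedist}, $m=\frac14d\log d+\frac12\theta d+o(d)$.

Let $D$ and $\Lambda$ be the duration of a slab and its gain in depth. For $e\in\{0,1\}$, let $U_e(s)$ be the probability that some initial segment of an i.i.d.\ sequence of slabs has total duration $s$ and total gain congruent to $e$ modulo $2$. Both $(D,\Lambda)=(1,1)$ and $(D,\Lambda)=(2,1)$ have positive probability. The renewal theorem gives $U_0(s)+U_1(s)\to1/\E D$. The generating function of $U_0-U_1$ is $1/(1-\E[(-1)^\Lambda\zeta^D])$, whose denominator has no zero with $|\zeta|\le1$. By Wiener's lemma, $U_0(s)-U_1(s)\to0$. So $U_e(s)\to1/(2\E D)$.

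Condition on the initial piece. The probability of a given final piece together with $m\equiv e$ is the product of the probabilities of its slabs, multiplied by $U_e(s)$, where $s$ is the time left for the middle piece. These products sum to $\E D$ over all marked final pieces. All but $o(1)$ of this mass leaves $s\ge t/2$. It follows that, up to $o(1)$ in total variation, the two end pieces and the parity of $m$ are independent, and this parity is uniform.

\emph{Step 4: the labels.} Give the three pieces independent uniform proper labelings. They form a proper labeling of the whole explored tree with probability $1-O(\log d/d)$, and given this they form a uniform one. So we may treat the three labelings as independent.

Then $X_t=\xi+\xi'$. Here $\xi$ is determined by the labeled end pieces and satisfies $|\xi|=O(R)$, while $\xi'$ is the position of an independent non-backtracking walk after $m$ steps. By Lemma~\ref{lem-NB} and Step 3, $\xi'$ is asymptotically independent of the labeled end pieces and has law $g$. Translation by $\xi$ changes $|\xi|$ factors of the product measure $g$, each by $O(b^2)$ in squared Hellinger distance, and $Rb^2\to0$. Hence $X_t$ and the two labeled end pieces are asymptotically independent in total variation, and $X_t$ has asymptotic law $g$.

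\emph{Step 5: the environment.} Given the exploration, the unrevealed edges are still independent. By~\eqref{eq-embed}, every visited vertex within Hamming distance $R+2$ of $0$ belongs to the initial piece. Likewise, every visited vertex within that distance of $X_t$ belongs to the final piece. W.h.p.\ the two balls are disjoint. Thus $\omega[0]$ and $\omega[X_t]$ are generated from the respective labeled end pieces by independent randomizations. So the law of $(\omega[0],X_t,\omega[X_t])$ is within $o(1)$ of a product measure.

It remains to identify the last marginal. By reversibility and translation invariance, weighting by $\deg(0)$ makes the environment seen from the walker stationary. The size of the component does not change along the walk. So under $\P^*$ the law of $\omega[X_t]$ is exactly $\mathbb B$.
\end{proof}

\subsection{The quenched law}
The next lemma says that a regular trajectory is unlikely to visit a given small set far from its two ends.

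\begin{lemma}\label{lem-key}
Let $W\subset Q$ contain $0$ and $z$, with $|W|\le d^3$. Let $\mathcal G_W$ be generated by the edges with both ends in $W$. Let $\mathcal A_W$ be the event that the trajectory is regular, $X_t=z$, and $X_s\in W$ for some $s\in[R,t-R]$. Then almost surely
\[
\P(\mathcal A_W\mid\mathcal G_W)\le2^{-d}\exp(-d^{0.8})\,.
\]
\end{lemma}
\begin{proof}
On $\mathcal A_W$, let $i<j$ be consecutive times of visits to $W$ with the largest difference $G=j-i$. Then $t-G\ge R$. Using visit times as endpoints, cut $[0,i]$ and $[j,t]$ greedily into intervals with lengths in $[d^{0.75},d^{0.75}+G]$. This leaves at most two remainders, each shorter than $d^{0.75}$. The intervals thus have total length at least $(t-G)/2$, and there are $O(d^{0.25}\log d)$ of them.

Fix $i,j$, the cutting times, the positions at all these times, and the positions $X_{i+1}$ and $X_{j-1}$, consistently with~\eqref{eq-reg}. There are $\exp(O(d^{0.3}))$ choices. We bound the probability of each by the Markov property.

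Over an interval of length $s\ge d^{0.75}$, condition~\eqref{eq-reg} forces a displacement of $\Omega(\min\{s,d\})$. For our intervals $s\le G+d$, so this is $\Omega(sd/(G+d))$. By~\eqref{eq-VC}, for every $\omega$ the intervals together contribute a factor of at most
\begin{equation}\label{eq-gain}
\exp\Big(O(d^{0.3})-c\,(t-G)\frac{d^2}{(G+d)^2}\Big)\,,
\end{equation}
where $c>0$ is a constant. If $G\le d(\log\log d)^2$, this is already less than $\e^{-2d}$.

Suppose that $G$ is larger. From time $i+1$ to time $j-1$, the walk moves between two prescribed vertices $a,a'$ without entering $W$. The probability of this, given $\omega$, depends only on edges with an end outside $W$. It is therefore independent of $\mathcal G_W$, and its expectation is at most $\E P^{G-2}(a,a')$. Let $k=|a-a'|$. By the symmetry of the cube, this expectation is the same for all $\binom dk$ vertices at distance $k$ from $a$. So it is at most
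\[
\binom dk^{-1}\le(d+1)\,2^{-d}\,\e^{(d-2k)^2/d}\le2^{-d}\exp\big(2d\,\e^{-1.8\nu G/d}+O(d^{0.4})\big)\,,
\]
where the last step uses~\eqref{eq-reg}.

We compare the exponent here with the negative term in~\eqref{eq-gain}, which has size $\Omega((t-G)/\log^2d)$. If $G\le t/2$, the former is $o(d/\log d)$ and the latter is $\Omega(d/\log d)$. If $G>t/2$, the former is $O(d^{0.55})$ and the latter is $\Omega(d^{0.9}/\log^2d)$. Summing over all the choices completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-quenched}}]
Write $Z(z)=\sum_{\mathbf x}P_\omega(\mathbf x)$. The sum runs over the regular trajectories from $0$ to $z$, and $P_\omega(\mathbf x)$ is the probability of $\mathbf x$ given $\omega$. Let $W(\mathbf x)$ be the set of vertices within Hamming distance $1$ of $\mathbf x$, so that $|W(\mathbf x)|\le d^3$. The variable $P_\omega(\mathbf x)$ depends only on the edges incident to $\mathbf x$. In particular it is $\mathcal G_{W(\mathbf x)}$-measurable.

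Suppose that $\mathbf x'$ avoids $W(\mathbf x)$ during $[R,t-R]$. Then every edge incident to both trajectories lies within distance $R+1$ of $0$ or of $z$. So $P_\omega(\mathbf x)$ and $P_\omega(\mathbf x')$ are conditionally independent given $\cF_z$. For all other pairs, we bound the conditional covariance by the conditional expectation of the product. By Lemma~\ref{lem-key},
\[
\E\Var(Z(z)\mid\cF_z)\le\sum_{\mathbf x}\E\big[P_\omega(\mathbf x)\,\P(\mathcal A_{W(\mathbf x)}\mid\mathcal G_{W(\mathbf x)})\big]\le2^{-d}\e^{-d^{0.8}}\,\E Z(z)\,.
\]
Take square roots and sum over $z$. Since $\sum_z\E Z(z)\le1$, Cauchy--Schwarz gives the result.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main-cutoff}}]
If the balls of radius $R+2$ about $0$ and $z$ are disjoint, then $\omega[0]$ and $\omega[z]$ are independent under $\P$. The remaining $z$ carry mass $o(1)$ under $g$. So the second assertion of Theorem~\ref{thm-annealed} says that
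\[
\sum_z\E\Big[\chi(0)\,\big|\E[P^t(0,z)\mid\cF_z]-g(z)\chi(z)/\bar\chi\big|\Big]\to0\,.
\]
The first assertion says that $\sum_z\E[\chi(0)(P^t(0,z)-Z(z))]\to0$, and the terms here are nonnegative. Since $\chi(0)\le d$ is $\cF_z$-measurable, combining these with Theorem~\ref{thm-quenched} gives
\begin{equation}\label{eq-final}
\E\Big[\chi(0)\sum_z\big|P^t(0,z)-g(z)\chi(z)/\bar\chi\big|\Big]\to0\,.
\end{equation}

The variables $\chi(z)$ have bounded variance, and each is independent of all but $\e^{o(d)}$ of the others. So for deterministic weights $f$ with $\sum f(z)^2=O(2^{-d})$, in probability
\begin{equation}\label{eq-lln}
\sum_zf(z)\big(\chi(z)-\bar\chi\big)\to0\,.
\end{equation}
Take $f\equiv2^{-d}$ and use~\eqref{eq-chi}. This shows that the sum of the degrees in $\GC$ is $(\bar\chi+o(1))2^d$ w.h.p. By~\eqref{eq-chi} again, $\chi(z)/\bar\chi$ may be replaced by $2^d\pi(z)$ in any sum over $z$ with deterministic weights of bounded total mass, at a cost that tends to $0$ in probability. As $\chi(0)\ge1$ w.h.p.\ on the event $0\in\GC$, \eqref{eq-llt} follows from~\eqref{eq-final}.

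Finally, $\sum g(z)^2=2^{-d}(1+b^2)^d=O(2^{-d})$. So~\eqref{eq-llt} and~\eqref{eq-lln}, with $f=|g-2^{-d}|$, give
\[
\|P^t(0,\cdot)-\pi\|_{\mathrm{TV}}-\tfrac12\sum_z|g(z)-2^{-d}|\to0
\]
in probability. For uniform $z$, the central limit theorem shows that $\log(2^dg(z))$ converges in law to a normal variable with mean $-\frac12\e^{-2\theta}$ and variance $\e^{-2\theta}$. The variables $2^dg(z)$ are bounded in $L^2$. Hence $\frac12\sum_z|g(z)-2^{-d}|\to2\Phi(\frac12\e^{-\theta})-1$, which proves~\eqref{eq-profile}.
\end{proof}

\end{document}
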